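\documentclass[10pt,conference]{IEEEtran}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}

\begin{document}

\title{On the Alphabet Size Needed for Multicast over Packet Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
``Further Results on Coding for Reliable Communication over Packet
Networks'' (Lun, M\'edard, Koetter, and Effros, 2005) reaches the
min-cut by linear coding over a field that is allowed to grow. How
large an alphabet is really needed has been open since 2004. For
multicast to $N$ sinks, any field with at least $N$ elements suffices,
while the known lower bound is of order $\sqrt{N}$. We close this gap,
up to logarithmic factors, in two steps. First, we give networks on
which scalar linear codes need a field of size $\Omega(N/\log^2 N)$.
Second, we give networks on which every code, linear or not, needs an
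alphabet of size $\Omega(N/\log^5 N)$. The shortest packet length that
serves all networks with $N$ sinks is therefore $(1+o(1))\log_2 N$
bits, and linear coding attains it.
\end{abstract}

\section{Introduction}

This paper takes up a question left by \cite{lmke05}, where random
linear coding is shown to achieve the capacity of lossy packet networks
in the limit of a large field. A large field costs packet length and
computation, so it has long been asked how small the alphabet can be if
the min-cut is to be met exactly. Coding achieves the multicast min-cut
\cite{acl00}, linear codes suffice \cite{lyc03,kom03}, and a field with
at least $N$ elements is enough for $N$ sinks \cite{jsc05} (see also
\cite{hmk06}). In the other direction, Rasala Lehman and Lehman
\cite{lel04} and Feder, Ron, and Tavory \cite{frt03} gave networks
that need an alphabet of size $\Omega(\sqrt{N})$. Fragouli and Soljanin
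\cite{frs06,frs07} showed that $O(\sqrt{N})$ suffices when the min-cut
is two, and left open whether it always does. Later work showed that a
larger field can fail where a smaller one succeeds \cite{syl15}, and
that vector codes can use smaller alphabets than scalar ones
\cite{etw18}. To our knowledge, no lower bound growing faster than
$\sqrt{N}$ was known, even for scalar linear codes.

We show that the upper bound is the right one, up to logarithmic
factors. For every $q$, there is a network with $O(q\log^2 q)$ sinks
that has no scalar linear solution over any field of size at most $q$
(Theorem~\ref{thm:linear}). Our main result removes the assumption of
linearity: there is a network with $O(q\log^5 q)$ sinks that has no
solution at all over any alphabet of size at most $q$
(Theorem~\ref{thm:general}). The same bounds hold for a single sink
that must be served under each of $N$ given loss patterns.

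The earlier lower bounds spend one sink on each pair among about $q$
packets. We instead let each sink check many disjoint cycles of a
graph, and we choose the cycles at random. A union bound over all codes
then disposes of linear codes. Nonlinear codes are too numerous for
this, so we add sinks that force them to have symmetries, and take the
union bound over the symmetries. Conditions on the products of
coefficients around cycles appear in \cite{syl15} and, for storage
codes, in \cite{klr19}. Our graph is that of Bene\v{s} \cite{ben65},
Lemma~\ref{lem:coins} adapts the entropy method of \cite{gls15}, and
our symmetry groups are the nuclei of quasigroup theory \cite{bru58}.
The only outside result used in the lower bounds is an estimate of the
number of finite groups \cite{pyb93}.

\section{Network model}

A network is a finite directed acyclic graph with a source $s$ and $N$
sinks. Each arc delivers one packet, which is a symbol from a finite
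alphabet $\Sigma$ with $|\Sigma|\ge 2$. We write $h$ for the smallest
min-cut between $s$ and a sink. Losses are absent until
Section~\ref{sec:loss}.

We describe our networks by variables, gates, and tests. Let $V$ be a
finite set of \emph{variables}. A \emph{gate} is a set of two or three
variables, and a gate with two variables is also called an \emph{edge}.
A \emph{test} is a set of gates, each matched with one of its own
variables, no variable being matched twice. A union of tests whose
gates involve disjoint sets of variables is again a test.

The corresponding network has a node for each variable $v$, with one
arc from $s$ to $v$. Each gate $e$ has two nodes $e^-$ and $e^+$, an
arc from each of its variables to $e^-$, and one arc from $e^-$ to
$e^+$. Each test has a sink. This sink has an arc from $e^+$ for every
gate $e$ of the test, and an arc from every unmatched variable.

Routing each matched variable through its gate, and each unmatched
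variable directly, gives $|V|$ arc-disjoint paths to every sink. Hence
$h=|V|$, and $N$ is the number of tests.

\section{Coding schemes}

A \emph{code} over $\Sigma$ has a message in $\Sigma^h$. The packet on
an arc leaving $s$ is a function of the message, and the packet on any
other arc is a function of the packets entering its tail. The code is a
\emph{solution} if every sink can recover the message.

A code is \emph{scalar linear} if $\Sigma$ is a field and all these
functions are linear. It is \emph{additive} if $\Sigma$ is an abelian
group and all the functions are homomorphisms. Additive codes include
vector linear codes and linear codes over rings and modules. Every
network has a scalar linear solution over every field with at least $N$
elements \cite{jsc05}.

Consider a solution for a network described by gates and tests. Let
$x_v$ be the packet on the arc from $s$ to $v$. These packets determine
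the message, so every \emph{assignment} $x\in\Sigma^V$ arises from
exactly one message. The packet from $e^-$ to $e^+$ is a function $f_e$
of the variables of $e$, and we call it the value of the gate.
Decodability then gives the following condition.
\begin{quote}
$(*)$ For each test, an assignment is determined by the values of the
gates of the test and of its unmatched variables.
\end{quote}

Suppose that every variable lies in at most $\Delta$ gates. Greedy
coloring splits the gates into $3\Delta$ classes of pairwise disjoint
gates. With three tests per class, we can match every gate with each of
its variables in turn. We always include these $9\Delta$ tests. By
$(*)$, they force each $f_e$ to be a bijection of any one variable when
the others are fixed. We call such gates \emph{Latin}.

\section{Converse theorems}

In this section, we fix an integer $q\ge2$ and build networks that
defeat all alphabets of size at most $q$. We write $\log$ for $\log_2$,
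and all implied constants are absolute.

\subsection{Linear codes}

\subsubsection{Cycles in the Bene\v{s} graph}

Take $w=2^k$ with $32q\le w<64q$. The Bene\v{s} graph has vertices
$(i,a)$, where $0\le i\le 2k$ is the \emph{layer} and $a\in\{0,1\}^k$
is the \emph{address}. For $1\le i\le k$, step $i$ joins $(i-1,a)$ to
$(i,a')$ whenever $a$ and $a'$ agree outside bit $i$. The edges of one
step form $w/2$ disjoint copies of $K_{2,2}$, called \emph{switches}.
The remaining edges are the images of these under the reflection
$(i,a)\mapsto(2k-i,a)$. There are $4kw$ edges in all.

We take the vertices as variables and the edges as gates. A set of
vertex-disjoint cycles is a test, since we can orient each cycle and
match each edge with its head.

For addresses $u$ and $b$, let $P(u,b)$ be the path that starts at
$(0,u)$, sets bit $i$ to $b_i$ in step $i$, and then continues from
$(k,b)$ to $(2k,u)$ by reflection. Suppose that $b$ and $b'$ first
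differ in bit $j+1$, where $0\le j<k$. Then $P(u,b)$ and $P(u,b')$
share their first $j$ and last $j$ edges. The remaining edges form a
cycle, which we call the cycle \emph{between} the two paths.

Let $\mu_j$ be the law of this cycle when $u$, $b$, and $b'$ are
uniform, given that the first difference is in bit $j+1$. Under
$\mu_j$, the vertex of the cycle in layer $j$ is uniform, and bits
$j+2,\ldots,k$ of its two vertices in layer $k$ are uniform and
independent. We say that a set $B$ of cycles is \emph{large} if
\begin{equation}
\sum_{j=0}^{k-1}2^{-j-1}\mu_j(B)\ge\frac{1}{32q}.
\label{eqn:large}
\end{equation}

Large sets arise from the following \emph{coloring criterion}. Suppose
that, for at least half of the addresses $u$, we can color at least
half of the paths $P(u,b)$, using at most $2q$ colors for each $u$.
Suppose also that $B$ contains the cycle between any two distinct paths
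with the same $u$ and the same color. Then $B$ is large.

Indeed, let $u$, $b$, and $b'$ be independent and uniform. By the
Cauchy--Schwarz inequality, $P(u,b)$ and $P(u,b')$ are both colored and
have the same color with probability at least
$\frac12\cdot\frac14\cdot\frac1{2q}$. The event $b=b'$ has probability
$1/w\le 1/(32q)$, and the first difference is in bit $j+1$ with
probability $2^{-j-1}$. This gives (\ref{eqn:large}).

\subsubsection{Choosing the sinks}

We wish to hit many large sets with few tests. The cycles in one test
must be disjoint, so they cannot be drawn independently. The next lemma
shows that little is lost.

\begin{Lem}
Let finitely many independent fair coins be arranged in a fixed order.
Each of several readers inspects a fixed number of coins in increasing
order, choosing each coin as a function of the values it has already
seen. Suppose that, for every outcome, each coin is inspected by at
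most two readers. If the event $E_r$ is determined by the values seen
by reader $r$, then
\[
\Pr(\text{no $E_r$ occurs})\le
\exp\Big(-\frac12\sum_r\Pr(E_r)\Big).
\]
\label{lem:coins}
\end{Lem}

To prove this, let $p>0$ be the probability on the left, and let $Q$ be
the law of the coins given that no $E_r$ occurs. For each coin $c$, let
$d_c$ be the divergence, in nats, of its $Q$-conditional law given all
earlier coins from the law of a fair coin. By the chain rule,
$\sum_c\mathbb{E}_Q[d_c]=\ln(1/p)$.

The string $Z_r$ of values seen by reader $r$ is uniform under the
original law. Under $Q$ it avoids $E_r$, so its divergence from the
uniform law is at least $-\ln(1-\Pr(E_r))\ge\Pr(E_r)$. On the other
hand, a prefix of $Z_r$ determines the next coin $c$ to be inspected,
and whether that prefix occurs depends only on the coins before $c$. By
the chain rule and the convexity of divergence, the divergence of $Z_r$
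is therefore at most
\[
\mathbb{E}_Q\Big[\sum_{c\text{ inspected by }r}d_c\Big].
\]
Summing over $r$ gives $\sum_r\Pr(E_r)\le2\ln(1/p)$, which proves the
lemma.

We now define a random test of \emph{depth} $j$. For each switch in
steps $j+2,\ldots,k$, a coin selects one of its two perfect matchings.
For each switch in step $j+1$, a coin selects one of its two vertices
in layer $j$. From that vertex, we go to both of its neighbors in layer
$j+1$, follow the selected matchings to layer $k$, and continue by
reflection. We obtain $w/2$ vertex-disjoint cycles, one for each switch
in step $j+1$.

Regard these cycles as readers. Order the coins by step and, within
each step after step $j+1$, put first the switches whose bit $j+1$ is
zero. The two sides of a cycle differ in bit $j+1$, so they inspect
different coins. Every coin is inspected by at most two cycles, and a
cycle picked uniformly from the test has law $\mu_j$. By
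Lemma~\ref{lem:coins}, the test contains no cycle of a given set $B$
with probability at most
\begin{equation}
\exp(-w\mu_j(B)/4).
\label{eqn:miss}
\end{equation}

Since $\sum_{j\ge0}2^{-j-1}(4/3)^j=3/2$, every large set $B$ has some
$j$ with $\mu_j(B)\ge(4/3)^j/(48q)$. Given $M\ge1$, draw
\[
\lceil 200\,q\,(M/w)\,(3/4)^j\rceil
\]
independent tests of depth $j$, for each $j$. By (\ref{eqn:miss}), they
all miss a given large set with probability at most
$\exp(-200M/192)<e^{-M}$. A union bound gives the following lemma.

\begin{Lem}
For any collection of at most $e^M$ large sets, there are at most
$k+800qM/w$ tests, each made of vertex-disjoint cycles, such that every
set in the collection contains a cycle of one of the tests.
\label{lem:hit}
\end{Lem}

\subsubsection{Scalar and vector codes}

Consider an additive code with Latin gates on the Bene\v{s} graph, with
$|\Sigma|\le q$. For an edge $e$ from $v$ to a vertex $v'$ in the next
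layer, we have $f_e=\alpha_e x_v+\beta_e x_{v'}$, where $\alpha_e$ and
$\beta_e$ are automorphisms of $\Sigma$. Thus $f_e=0$ exactly when
$x_{v'}=\gamma_e x_v$, where $\gamma_e=-\beta_e^{-1}\alpha_e$.

Let $B$ be the set of cycles that carry a nonzero assignment on which
all their gates vanish. By $(*)$, no test of a solution contains a
cycle of $B$, because its sink would confuse this assignment with zero.

The set $B$ is large. To see this, fix a nonzero $\lambda\in\Sigma$,
and color $P(u,b)$ by the image of $\lambda$ under the maps $\gamma_e$
along it. If two paths with the same $u$ have the same color, then the
values propagated along them agree on their common first part. They
also agree on their common last part, since each $\gamma_e$ is
invertible. So the cycle between them lies in $B$, and the coloring
criterion applies.

It remains to count the sets $B$, each of which is determined by
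$\Sigma$ and the $\gamma_e$. For scalar linear codes there are at most
$q\cdot q^{4kw}$ of them, so we may take $M=O(kw\log q)$. For additive
codes, there are at most $q^2$ abelian groups of order at most $q$.
Each is generated by at most $\log q$ elements, and so has at most
$q^{\log q}$ automorphisms. Hence we may take $M=O(kw\log^2q)$. The
tests of Lemma~\ref{lem:hit}, together with the $36$ tests that make
the gates Latin, now give our first theorem.

\begin{Thm}
For every $q\ge2$, there is a network with $O(q\log^2q)$ sinks that has
no scalar linear solution over any field of size at most $q$. There is
also a network with $O(q\log^3q)$ sinks that has no additive solution
over any alphabet of size at most $q$. Both networks have
$h=O(q\log q)$.
\label{thm:linear}
\end{Thm}

\subsection{Arbitrary codes}

We now drop linearity. Throughout, the gates are Latin and
$|\Sigma|\le q$. We first choose tests that force one of a few given
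paths to have no symmetry. We then choose further tests that allow only
a small fraction of the copies of any such path to lack symmetry.

\subsubsection{Symmetries}

A \emph{symmetry} of an edge $e$ is a pair $(g,g')$ of permutations of
$\Sigma$ such that
\[
f_e(g(x),g'(z))=f_e(x,z)\qquad\text{for all }x,z\in\Sigma.
\]
The symmetries of $e$ form a group $\Gamma_e$. If $g$ has a fixed
point, then $g'$ is the identity because $f_e$ is Latin, and then so is
$g$. The same holds with $g$ and $g'$ exchanged. It follows that each
component of a symmetry determines the other, and that
$|\Gamma_e|\le q$.

A \emph{labeling} of a path or cycle gives each of its vertices a
permutation other than the identity, so that the two labels on every
edge form a symmetry of that edge. One label determines all the others.
We call a path or cycle \emph{symmetric} if it has a labeling. No test
of a solution contains a symmetric cycle: applying the labels to the
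variables of the cycle changes the assignment, but changes no gate of
the test, contrary to $(*)$.

Although there are many codes, there are few possibilities for which
paths and cycles are symmetric. We need the following result, which we
quote without proof.

\begin{Lem}
\cite{pyb93} The number of isomorphism classes of groups of order at
most $q$ is $2^{O(\log^3q)}$.
\label{lem:groups}
\end{Lem}

Consider a graph with $E$ edges and maximum degree at most four.
Identify each $\Gamma_e$ with a fixed representative of its isomorphism
class. For any two edges $e$ and $e'$ with a common vertex, record the
pairs in $\Gamma_e\times\Gamma_{e'}$ that have the same component at
that vertex. These pairs form a subgroup, which is generated by at most
$2\log q$ elements. So there are at most $q^{4\log q}$ possibilities
for it.

A path or cycle is symmetric exactly when we can choose nonidentity
elements on its edges so that consecutive ones form recorded pairs. By
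Lemma~\ref{lem:groups}, as the alphabet and the code vary, the set of
symmetric paths and cycles therefore takes at most
\begin{equation}
\exp(O(E\log^3q))
\label{eqn:count}
\end{equation}
different values.

In the Bene\v{s} graph, call an address $u$ \emph{rich} if some
permutation is the first label in labelings of at least half of the
paths $P(u,b)$. Call it \emph{poor} otherwise. For a rich address, fix
such a permutation and color each of these paths by its last label. Two
edges meet $(2k,u)$, so there are at most $2q$ colors. Two paths of the
same color have the same labels on their common first and last parts,
so the cycle between them is symmetric.

Hence, if at least half of the addresses are rich, the set of symmetric
cycles is large. Apply Lemma~\ref{lem:hit} with $M=O(kw\log^3q)$, as
(\ref{eqn:count}) allows. We obtain $O(q\log^4q)$ tests, the
\emph{cycle tests}, with the following property: in any code that
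passes them, more than half of the addresses are poor.

\subsubsection{Long paths}

A \emph{module} consists of $m=4\lceil\log(4q)\rceil$ disjoint copies
of the Bene\v{s} graph, called \emph{blocks}. For each address $u$, an
edge joins $(2k,u)$ in each block to $(0,u)$ in the next. A \emph{long
path} with address $u$ follows paths $P(u,b^1),\ldots,P(u,b^m)$ through
the successive blocks.

Suppose that every block passes the cycle tests. On average, an address
is then poor in more than $m/2$ blocks. So at least a third of the
addresses are poor in at least $m/4$ blocks.

Take such an address $u$, and choose $b^1,\ldots,b^m$ independently and
uniformly. There are at most $2q$ candidates for the first label of the
long path. Fix one of them. The label with which the path enters a
block, if there is one, is determined by the earlier choices. If $u$ is
poor in that block, the labeling extends through the block with
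conditional probability less than $1/2$. The long path is therefore
symmetric with probability at most $2q\cdot2^{-m/4}\le1/2$. We conclude
that at least a sixth of all long paths are not symmetric.

A \emph{routing} selects a perfect matching in every switch of every
block, and uses the reflected matchings in the second half of each
block. It yields $w$ vertex-disjoint long paths, one for each address.
If the matchings are selected by fair coins, each path is uniform among
the long paths with its address, and each coin is inspected by two
paths. By Lemma~\ref{lem:coins}, all $w$ paths are symmetric with
probability at most $e^{-w/12}$.

A module has $O(mkw)$ edges and maximum degree four. By
(\ref{eqn:count}), the set of symmetric long paths has
$\exp(O(w\log^5q))$ possible values. A union bound over these values
gives the next lemma.

\begin{Lem}
There is a list of $R=O(\log^5q)$ routings with the following property.
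For every code on a module in which each block passes the cycle tests,
at least one of the $Rw$ long paths of these routings is not symmetric.
\label{lem:paths}
\end{Lem}

\subsubsection{Circuits}

A \emph{circuit} is a nonempty sequence of gates together with an
\emph{input} variable. Each gate contains exactly one variable, its
\emph{result}, that is neither the input nor a variable of an earlier
gate. The result of the last gate is the \emph{output}.

A \emph{setting} is a choice of values for the gates. Because the gates
are Latin, a setting and a value for the input determine all the
variables. So each setting defines a map $\pi:\Sigma\to\Sigma$ from
input to output. For any $x$ and $z$, some setting has $\pi(x)=z$: give
the variables any such values and read off the gates.

We call a circuit \emph{invertible} if all its maps are permutations.
Any path is an invertible circuit. For a circuit $F$, define
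\begin{gather*}
A_F(x,x',z)=\{\pi(x')\,|\,\pi\text{ is a map of $F$, }\pi(x)=z\},\\
\kappa(F)=\min_{x\ne x',\,z}|A_F(x,x',z)|.
\end{gather*}
Thus $1\le\kappa(F)\le q$.

Let $FF'$ denote two invertible circuits in series. For maps $\pi$ of
$F$ and $\pi'$ of $F'$, we have
\begin{equation}
\begin{split}
A_{FF'}(x,x',\pi'(a))&\supset\pi'(A_F(x,x',a)),\\
A_{FF'}(x,x',z)&\supset A_{F'}(\pi(x),\pi(x'),z).
\end{split}
\label{eqn:series}
\end{equation}
Hence $\kappa(FF')\ge\max\{\kappa(F),\kappa(F')\}$.

A circuit of \emph{level zero} is a long path, extended at each end by
one edge to a new variable.

\begin{Lem}
If a circuit $F$ of level zero has $\kappa(F)=1$, then its long path is
symmetric.
\label{lem:leaf}
\end{Lem}

To prove this, choose $x\ne x'$ and $z$ with $|A_F(x,x',z)|=1$. For a
vertex $v$ of the long path, let $F_v$ be the part of $F$ that ends at
$v$. The rest of $F$ can map any $a$ to $z$. By (\ref{eqn:series}), the
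set $A_{F_v}(x,x',a)$ therefore has a single element, which we call
$g_v(a)$. We have $g_v(a)\ne a$ because $F_v$ is invertible.

Let $e$ be the edge from $v$ to the next vertex $v'$ of the long path,
and let $a,a'\in\Sigma$. Take a setting of $F_v$ that maps $x$ to $a$,
and give $e$ the value $f_e(a,a')$. The input $x$ now gives the values
$a$ and $a'$ to $v$ and $v'$, so the input $x'$ gives them the values
$g_v(a)$ and $g_{v'}(a')$. Thus
\[
f_e(g_v(a),g_{v'}(a'))=f_e(a,a')\qquad\text{for all }a,a'.
\]
Since $f_e$ is Latin, this identity makes $g_v$ and $g_{v'}$ injective.
The maps $g_v$ therefore form a labeling, which proves the lemma.

A circuit $G$ of \emph{level} $i\ge1$ is built from three circuits
$F_1$, $F_2$, and $F_3$ of level $i-1$ on disjoint sets of variables.
We take new variables $t$, $t^*$, and $t'$, with $t$ as the input and
$t'$ as the output, and we add
\begin{itemize}
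\item edges from $t$ to the inputs of $F_1$ and $F_2$;
\item an edge from the output of $F_1$ to the input of $F_3$;
\item a gate on the output of $F_3$, the output of $F_2$, and $t^*$,
with result $t^*$; and
\item an edge from $t^*$ to $t'$.
\end{itemize}
So $G$ runs $F_1$ and $F_3$ in series, runs $F_2$ alongside them, and
merges the two branches.

\begin{Lem}
Suppose that $F_1$, $F_2$, and $F_3$ are invertible. Then
$\kappa(G)\ge\max_j\kappa(F_j)$. Moreover, if $\kappa(F_j)\ge K\ge2$
for all three $j$, then $\kappa(G)\ge K+1$.
\label{lem:growth}
\end{Lem}

For the proof, let $F_j^+$ be $F_j$ preceded by its new edge, so that
$\kappa(F_j^+)\ge\kappa(F_j)$. Choose $x\ne x'$ and $z$ with
$|A_G(x,x',z)|=\kappa(G)$, and put
\[
A(a)=A_{F_1^+F_3^+}(x,x',a),\qquad A'(a')=A_{F_2^+}(x,x',a').
\]
Let $C(c)$ be the set of values that the input $x'$ gives to $t^*$,
over all settings in which the input $x$ gives it the value $c$. The
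last edge of $G$ can map $c$ to $z$ by a permutation, so
$|C(c)|\le\kappa(G)$ for every $c$.

Fix a value for the three-variable gate, and write $a\circ a'$ for its
result when the two branches deliver $a$ and $a'$. This operation is
injective in each argument. The two branches have no gate in common, so
their settings can be chosen separately. Hence
\begin{equation}
A(a)\circ A'(a')\subset C(a\circ a')\qquad\text{for all }a,a'.
\label{eqn:merge}
\end{equation}
It follows that $|A(a)|\le\kappa(G)$ and $|A'(a')|\le\kappa(G)$. With
(\ref{eqn:series}), this proves the first claim.

For the second claim, suppose that $\kappa(G)=K$. Then all the sets
$A(a)$, $A'(a')$, and $C(c)$ have exactly $K$ elements. So, by
(\ref{eqn:merge}),
\[
\alpha\circ A'(a')=C(a\circ a')=A(a)\circ\alpha'
\]
for all $\alpha\in A(a)$ and $\alpha'\in A'(a')$. If $A(a)$ and
$A(\tilde a)$ share an element, the first equality gives
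$C(a\circ a')=C(\tilde a\circ a')$. The second equality then gives
$A(a)=A(\tilde a)$. Thus any two of the sets $A(a)$ are equal or
disjoint.

Now fix any $a_0$ and $z_0$. Since $K\ge2$, we can choose distinct
$\xi,\xi'\in A_{F_1^+}(x,x',a_0)$. Let $\pi$ be any map of $F_3^+$ with
$\pi(\xi)=z_0$. By (\ref{eqn:series}), both $z_0$ and $\pi(\xi')$ lie
in $A(\pi(a_0))$. This set does not depend on $\pi$, because only one
of the sets $A(a)$ contains $z_0$. Also $\pi(\xi')\ne z_0$, because
$\pi$ is a permutation. Therefore
\[
|A_{F_3^+}(\xi,\xi',z_0)|\le K-1,
\]
which contradicts $\kappa(F_3)\ge K$. This proves the lemma.

A circuit $G$ of level $i$ contains $3^i$ long paths. Let $\phi(G)$ be
the fraction of them that are not symmetric. If all the circuits of
lower level within $G$ are invertible, then
\begin{equation}
\phi(G)\le2^{\kappa(G)}(5/6)^i.
\label{eqn:fraction}
\end{equation}

We check this by induction, the case $i=0$ being trivial. If
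$\kappa(G)=1$, then Lemmas~\ref{lem:growth} and~\ref{lem:leaf} give
$\phi(G)=0$. If $\kappa(G)=K\ge2$, then Lemma~\ref{lem:growth} shows
that $\kappa(F_j)\le K$ for all $j$, and that $\kappa(F_j)\le K-1$ for
some $j$. Hence
\[
\phi(G)\le\tfrac13\big(2\cdot2^K+2^{K-1}\big)(5/6)^{i-1}=2^K(5/6)^i.
\]

Invertibility can be enforced by a test. In a circuit of any level,
choose a chain of variables from the input to the output, in which each
variable belongs to the gate whose result is the next one. Match each
gate of the chain with the variable that precedes its result. Match
every other gate with its result. Then the output is the only unmatched
variable of the circuit. If some setting mapped two inputs to the same
output, the two resulting assignments would violate $(*)$. So this test
forces the circuit to be invertible.

\subsubsection{The network}

Put
\[
D=4\big(q+\lceil\log(Rw)\rceil+1\big)=O(q),
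\]
and take $3^D$ disjoint modules. For each of the $R$ routings of
Lemma~\ref{lem:paths} and each address, the corresponding long path has
one copy in every module. We build a circuit of level $D$ on these
$3^D$ copies, using fresh variables and gates for everything outside
the modules. This gives $Rw$ circuits of level $D$.

The network has three kinds of tests.
\begin{enumerate}
\item Each cycle test is applied to all blocks of all modules at once.
This takes $O(q\log^4q)$ sinks.
\item For each routing and each $i=1,\ldots,D$, one test enforces the
invertibility of all the circuits of level $i$ that belong to this
routing. These circuits have disjoint sets of variables, because the
long paths of a routing are disjoint. This takes $RD=O(q\log^5q)$
sinks.
\item Every variable lies in at most $R+4$ gates, so $9(R+4)$ sinks
make all the gates Latin.
\end{enumerate}

Suppose that this network has a solution with $|\Sigma|\le q$. By
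Lemma~\ref{lem:paths}, in every module at least one of the $Rw$ chosen
long paths is not symmetric. So one of the $Rw$ circuits $G$ of level
$D$ has $\phi(G)\ge1/(Rw)$. But all the circuits are invertible, and
$(5/6)^4<1/2$, so (\ref{eqn:fraction}) gives
\[
\phi(G)\le2^{\,q-D/4}<\frac{1}{Rw}.
\]
Hence no such solution exists.

Let $\sigma(N)$ be the least integer such that every network with $N$
sinks has a solution over some alphabet of size at most $\sigma(N)$.
Duplicating a sink does not affect solvability, and there is a power of
two in $[N,2N)$. Combining our construction with the upper bound of
\cite{jsc05}, we arrive at the main theorem.

\begin{Thm}
For every $q\ge2$, there is a network with $O(q\log^5q)$ sinks that has
no solution, linear or nonlinear, over any alphabet of size at most
$q$. Consequently, there is a constant $c>0$ such that, for all
$N\ge2$,
\[
\frac{cN}{\log^5N}\le\sigma(N)<2N.
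\]
\label{thm:general}
\end{Thm}

\section{Packet length for a given set of loss patterns}
\label{sec:loss}

We finally return to lossy networks. Suppose that there is one sink and
no feedback, and that we are given $N$ loss patterns. Each pattern is a
set of arcs whose packets are lost, and each leaves $h$ arc-disjoint
paths to the sink. One code must deliver $h$ packets under every one of
these patterns.

For an upper bound, use the same linear code under all patterns, and
treat lost packets as zero. Each pattern has a nonzero transfer
determinant, of degree at most one in each coding coefficient
\cite{hmk06}. The product of these $N$ determinants has a nonzero value
over any field with more than $N$ elements. So packets of
$\lceil\log(N+1)\rceil$ bits suffice.

For a lower bound, take a network with $N$ sinks from
Theorem~\ref{thm:general} and merge its sinks into one node. Let
pattern $\ell$ erase all the arcs entering this node except those that
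entered the $\ell$th sink. No other node can observe the pattern. So a
code that survives all $N$ patterns is a solution for the original
network, and its packets must have at least
\[
\log N-5\log\log N-O(1)
\]
bits. For $N$ loss patterns, as for $N$ sinks, the worst-case packet
length is thus $(1+o(1))\log N$ bits.

These bounds concern delivery at exactly the min-cut in one use of the
network, so they do not conflict with the asymptotic capacity theorems
of \cite{lmke05}. We have not determined the correct power of $\log N$
in $\sigma(N)$. Moreover, the networks of Theorem~\ref{thm:general}
have $h$ exponential in $q$, and our arguments leave open the case in
which $h\ge3$ is fixed and $N$ grows.

\end{document}
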